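\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf Z}
\newcommand{\C}{\mathbf C}
\newcommand{\D}{\mathcal D}
\newcommand{\Sk}{\operatorname{Sk}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\ls}[1]{(\!(#1)\!)}

\title[Galois groups of two-dimensional fields]{Absolute Galois groups of
two-dimensional fields and topology of dual graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
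\keywords{Absolute Galois group, surface singularity, semi-global field,
dual graph, Witt equivalence}
\subjclass[2020]{12F10, 14J17, 12G05, 11E81}

\begin{document}

\begin{abstract}
For an algebraically closed field $k$ of characteristic zero, we classify the
absolute Galois groups of the finite extensions of $k\ls{x,y}$ and of
$k\ls t(x)$. A complete invariant is given by the cardinality of $k$ and the
skeleton of the dual graph of a regular model, labelled by genera and taken up
to homeomorphism. Self-intersection numbers play no role. The same invariant
classifies the cohomology rings modulo any prime and the Witt rings. In
particular, $k\ls{x,y}$ and $k\ls t(x)$ have isomorphic absolute Galois groups,
and a complex normal surface singularity has the Galois group of a smooth point
if and only if its link is a rational homology sphere.
\end{abstract}

\maketitle

\section{Introduction}

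Let $k$ be an algebraically closed field of characteristic zero. By a
\emph{two-dimensional field over $k$} we mean a finite extension $K$ of
$k\ls{x,y}$ (the \emph{local} case) or of $k\ls t(x)$ (the \emph{semi-global}
case). Thus $K$ is the fraction field of a complete normal surface singularity,
or the function field of a curve over $k\ls t$. We determine when two such
fields have isomorphic absolute Galois groups.

Finding the classes of fields that are characterized by their absolute Galois
groups is a central problem of birational anabelian geometry (see \cite{BT3}).
Over an algebraically closed field two opposite behaviors are known. The Galois
group of the function field of a curve over $k$ is free of rank $|k|$ \cite{Do},
so it retains nothing about the curve. In higher dimension, Bogomolov's program
recovers the function field from a small quotient of its Galois group. This was
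carried out over $\overline{\mathbf F}_p$ in \cite{BT2,Po}. The recent preprints
\cite{O1,O2} treat arbitrary algebraically closed fields, the second one using
only Milnor $K$-theory modulo a prime.

Much less is known about the fields considered here. Harbater and Stevenson
\cite{HS} showed that the absolute Galois group of $k\ls{x,y}$ is quasi-free,
although it is not free. It is moreover semi-free \cite{BHH}, and its commutator
subgroup is free \cite{Ha}. These results do not distinguish or identify the
groups of two different fields. To our knowledge that question has remained
open, even for the pair $k\ls{x,y}$ and $k\ls t(x)$. The parallel problem for
Witt rings is studied in \cite{GM} for curves over local fields.

Our answer is in terms of the dual graph of the closed fibre of a regular model
of $K$. We prune the trees of rational curves hanging from this graph and forget
all self-intersection numbers. What remains is a topological graph on which
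finitely many points carry a positive genus. We call it the \emph{skeleton}
$\Sk(K)$; see Definition~\ref{defsk}.

\begin{thmA}[Theorems~\ref{flexible} and \ref{recover}]
Let $K$ and $K'$ be two-dimensional fields over $k$ and $k'$, each of them local
or semi-global, and let $\ell$ be a prime. Then the conditions below are
equivalent.
\begin{enumerate}[(1)]
\item The absolute Galois groups $G_K$ and $G_{K'}$ are isomorphic.
\item The graded rings $H^*(K,\Z/\ell)$ and $H^*(K',\Z/\ell)$ are isomorphic.
\item The Witt rings of $K$ and $K'$ are isomorphic.
\item We have $|k|=|k'|$, and there is a homeomorphism $\Sk(K)\to\Sk(K')$
preserving the genus.
\end{enumerate}
\end{thmA}

The main point is that (4) implies (1). Over $\C$, the group $G_K$ is an inverse
limit of completed fundamental groups of link complements in a plumbed
$3$-manifold. These groups depend on the self-intersection numbers, but modulo
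$n$th powers only the residues of the numbers modulo $n$ matter. We correct a
wrong self-intersection number by blowing up along a curve in two different ways
on the two sides. This creates infinitely many new errors, which can be made as
divisible as we wish. We correct these in turn, and so on. For each $n$, only
finitely many corrections are visible modulo $n$, and a compactness argument of
the kind used in \cite{Do} produces the isomorphism. For the converse we detect
divisorial valuations in the cohomology ring, and we rebuild the graph from the
supports of Brauer classes.

\begin{corB}
The fields $k\ls{x,y}$ and $k\ls t(x)$ have isomorphic absolute Galois groups.
If $K$ is the fraction field of the completed local ring of a complex normal
surface singularity, then $G_K\simeq G_{\C\ls{x,y}}$ if and only if the link of
the singularity is a rational homology sphere.
\end{corB}

In particular $G_{k\ls{x,y}}$ is a semidirect product of a free profinite group
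of rank $|k|^{\aleph_0}$ by $\widehat\Z$. The corollary contrasts with Mumford's
theorem \cite{Mu} that the fundamental group of the link detects smooth points.
It also contrasts with the rigidity theorem of \cite{GUW} for Galois groups of
$3$-manifolds relative to Chebotarev links. Our isomorphisms do not in general
respect the inertia groups of curves (Remark~\ref{inertia}).

Without its labels, the skeleton is closely related to the core of the dual
graph, by which de Felipe \cite{dF} classifies the spaces of valuations of
normal surface singularities up to homeomorphism. We use from that paper the
reduction to isomorphic dual graphs, and the technique of matching two
resolutions along an arbitrary bijection of closed points. For the recovery of
dual graphs from fundamental groups of degenerating curves, see \cite{Mo}. We do
not treat positive residue characteristic or higher dimension.

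Section~\ref{s2} collects what we need about models and their fundamental
groups. Section~\ref{s3} contains the toric construction behind the corrections.
The isomorphisms are built in Section~\ref{s4}. In Section~\ref{s5} we recover
the skeleton and complete the proof of Theorem~A.

For a profinite group $G$ and $n\geq1$, we write $G/n$ for the quotient of $G$
by the closed subgroup generated by the $n$th powers. For a discrete group we
use the same notation after profinite completion. We fix a compatible system of
roots of unity in each base field.

\section{Models and dual graphs}\label{s2}

\subsection{Branches}\label{branches}
Let $R$ be the integral closure of $k[[x,y]]$ in $K$ in the local case, and let
$R=k[[t]]$ in the semi-global case. A \emph{model} of $K$ is a regular integral
scheme $X$, projective over $R$ and with function field $K$, whose reduced
closed fibre $X_0$ is a normal crossings divisor. We require the components of
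$X_0$ to be smooth, and any two of them to meet in at most one point. Models
exist \cite{Li}, any two are dominated by a third through blowing-ups of closed
points, and $X_0$ is connected.

We identify prime divisors with their valuations. Let $\D$ be the set of the
components of the closed fibres of all models. The other prime divisors are
called \emph{branches}. They are the closed points of the Dedekind scheme
$X\setminus X_0$, which does not depend on $X$. Since $R$ is complete, a branch
meets $X_0$ in a single point, and its residue field is a field of Laurent
series over $k$.

A closed point of a model is \emph{free} if it lies on only one component of the
closed fibre. Fix a closed point $P$, and consider the sequences
$P=P_0,P_1,\dots$ in which $P_{i+1}$ is a closed point of the divisor obtained
by blowing up $P_i$. As $R$ is complete, the branches through $P$ are the formal
branches at $P$ other than those of $X_0$. By the classical theory of infinitely
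near points, they correspond bijectively to the sequences in which almost all
points are free. Moreover, the union of the branch and the closed fibre has
normal crossings at $P_i$ if and only if $P_i,P_{i+1},\dots$ are all free.

A model $X$ \emph{resolves} a finite set $B$ of branches if $X_0\cup B$ has
normal crossings. We then denote by $\Gamma(X,B)$ the dual graph of this
divisor. The components of $X_0$ are weighted by their genus and
self-intersection number, and the elements of $B$ are called \emph{arrows}. We
put $\Gamma_X=\Gamma(X,\emptyset)$.

\subsection{The skeleton}

\begin{definition}\label{defsk}
Delete from $\Gamma_X$ a vertex of genus zero and degree one together with its
edge, and continue as long as possible. The \emph{skeleton} $\Sk(K)$ is the
topological realization of the remaining graph, equipped with the function that
equals the genus at the vertices and vanishes elsewhere. An isomorphism of
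skeleta is a homeomorphism preserving this function.
\end{definition}

If $\Gamma_X$ is a tree of rational curves, then $\Sk(K)$ is a point of genus
zero. Otherwise it is the smallest connected closed subset of $|\Gamma_X|$
containing all circles and all points of positive genus. Blowing up a node
subdivides an edge, blowing up a free point attaches a leaf, and in both cases
the new vertex has genus zero. So $\Sk(K)$ does not depend on $X$. The next lemma
is a labelled version of \cite[Proposition~4.9]{dF}.

\begin{lemma}\label{samegraph}
If $\Sk(K)\simeq\Sk(K')$, there are models $X$, $X'$ and an isomorphism of graphs
$\Gamma_X\to\Gamma_{X'}$ preserving the genus.
\end{lemma}

\begin{proof}
The two pruned graphs have subdivisions that are isomorphic as labelled graphs,
and these are obtained by blowing up nodes. Each dual graph then consists of this
common graph with a forest of rational curves attached. By blowing up free
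points, attach to each of them a copy of the forest of the other.
\end{proof}

\subsection{Plumbing groups}
Let $\Gamma$ be a finite connected simple graph whose vertices are either arrows,
of degree one, or carry weights $(g_v,e_v)$. To a weighted vertex $v$ we attach a
group with generators $\gamma_v$, $a_1,b_1,\dots,a_{g_v},b_{g_v}$, and
$\gamma_{vw}$ for each neighbor $w$. The relations say that $\gamma_v$ is central
and that
\begin{equation}\label{plumb}
\prod_i[a_i,b_i]\prod_w\gamma_{vw}=\gamma_v^{-e_v}.
\end{equation}
Along each edge joining weighted vertices $v$ and $w$, we identify
$(\gamma_v,\gamma_{vw})$ with $(\gamma_{wv},\gamma_w)$. For edges outside a fixed
maximal tree, the identification is made after conjugation by a new generator.
For an arrow $c$ attached to $v$ we put $\gamma_c=\gamma_{vc}$.

The resulting group $\pi(\Gamma)$ is the fundamental group of the $3$-manifold
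plumbed according to $\Gamma$, with one fibre removed for each arrow
\cite{Mu,Wag}. Hence neither $\pi(\Gamma)$ nor the conjugacy classes of the
$\gamma_c$ depend on the choices made. Two properties follow from \eqref{plumb}.

\begin{enumerate}[(P1)]
\item The group $\pi(\Gamma)/n$, with its generators, depends on the numbers
$e_v$ only modulo $n$.
\item Let $v_0,\dots,v_{s+1}$ be a path in which $v_0$ is weighted,
$v_1,\dots,v_s$ have genus zero and degree two, and $c=v_{s+1}$ is an arrow. Let
$w_0,\dots,w_{s+1}\in\Z^2$ satisfy $w_{i-1}+w_{i+1}=-e_{v_i}w_i$, with
$(w_0,w_1)$ a basis. Deleting $v_2,\dots,v_{s+1}$ and turning $v_1$ into an arrow
does not change $\pi(\Gamma)$. In the new presentation
$\gamma_c=\gamma_{v_0}^a\gamma_{v_1}^b$, where $w_{s+1}=aw_0+bw_1$.
\end{enumerate}

For a finite set $B$ of branches, let $\pi_B$ be the quotient of $G_K$ by the
closed normal subgroup generated by the inertia groups of the branches outside
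$B$. It is the \'etale fundamental group of $X\setminus(X_0\cup B)$, and
\begin{equation}\label{limit}
G_K=\varprojlim_{n,B}\ \pi_B/n .
\end{equation}
The following description is well known (compare \cite{GrM}). We recall how it
reduces to topology.

\begin{proposition}\label{presentation}
If $X$ resolves $B$, there is an isomorphism $\pi_B/n\simeq\pi(\Gamma(X,B))/n$
under which the inertia group of each $c\in B$ corresponds, up to conjugation, to
the subgroup generated by $\gamma_c$.
\end{proposition}

\begin{proof}
Let $\mathcal X\to X$ be the stack obtained by extracting an $n$th root of every
component of $X_0\cup B$. By Abhyankar's lemma, $\pi_1(\mathcal X)$ is the
quotient of $\pi_B$ by the $n$th powers of the inertia groups of these
components. So $\pi_1(\mathcal X)/n=\pi_B/n$. By Grothendieck's existence theorem
\cite{Ol}, $\mathcal X$ has the same fundamental group as
$\mathcal X_0=\mathcal X\times_XX_0$. This proper stack descends to a countable
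algebraically closed subfield of $k$, which we embed in $\C$. These base changes
preserve the fundamental group, so we may apply Riemann's existence theorem.

Over a component $E$ minus the nodes of $X_0\cup B$, the reduction of
$\mathcal X_0$ is the gerbe of $n$th roots of the normal bundle of $E$. Its
fundamental group is that of the associated circle bundle modulo the $n$th power
of the fibre. A neighborhood of a node has fundamental group $(\Z/n)^2$, the two
factors being the inertia groups of the two components. These pieces are glued
as in the plumbing construction. By van Kampen's theorem, the topological
fundamental group of $\mathcal X_0$ is therefore the quotient of
$\pi(\Gamma(X,B))$ by the $n$th powers of all $\gamma_v$ and $\gamma_c$.
\end{proof}

\section{Toric tools}\label{s3}

\subsection{Chains}\label{chains}
Let $\mathcal C$ be the set of primitive vectors $(p,q)\in\Z^2$ with $p>0$ and
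$q\geq0$, ordered by the slope $q/p$. A \emph{chain} is a sequence
$w_0=(1,0),w_1,\dots,w_r$ in $\mathcal C$ with $r\geq1$ and
$\det(w_i,w_{i+1})=1$. It is \emph{complete} if $\det(w_r,(0,1))=1$, and then we
put $w_{r+1}=(0,1)$. Every cone in $\Z^2$ has a regular subdivision. So every
chain extends to a complete one, and every non-empty finite subset of
$\mathcal C\setminus\{(1,0)\}$ lies in a chain that ends with its largest element.

Let $P$ be a free point of a model, lying on the component $E$. Choose regular
parameters $(z_1,z_2)$ at $P$ with $E=\{z_1=0\}$, and let $c_P$ be the branch
$\{z_2=0\}$. For $u=(p,q)\in\mathcal C$, let $E_u\in\D$ be the monomial valuation
with values $p$ and $q$ on $z_1$ and $z_2$. A complete chain is realized by
blowing up $P$ and then nodes of the total transform of $E\cup c_P$. On the
resulting model, $E=E_{w_0},E_{w_1},\dots,E_{w_r},c_P$ form a path. The new
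components are rational, and
\begin{equation}\label{selfint}
w_{i-1}+w_{i+1}=-E_{w_i}^2\,w_i\qquad(1\leq i\leq r).
\end{equation}
If $w_1=(a,1)$, the self-intersection number of $E$ has decreased by $a$.

For $u\neq(1,0)$, let $E_u^\circ$ be the set of closed points of $E_u$ that lie on
neither of its two neighbors in the path. This set does not depend on the chain.
A branch $c\neq c_P$ through $P$ passes through a point $Q\in E_u^\circ$ for
exactly one $u=(p,q)$, namely the one proportional to the orders of $z_1,z_2$ on
$c$. Intersecting $c$ with the divisor of $z_1$ gives
\begin{equation}\label{descent}
(c\cdot E)_P=p\,(c\cdot E_u)_Q .
\end{equation}

\subsection{Piecewise linear maps}
For $u\in\mathcal C$ define $\tau_u\in\mathrm{SL}_2(\Z)$ by
$\tau_u(w)=w+\det(u,w)u$. Note that $M\tau_uM^{-1}=\tau_{Mu}$ for
$M\in\mathrm{SL}_2(\Z)$, and that $\tau_u^j$ is congruent to the identity modulo
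$j$.

\begin{lemma}\label{PL}
Let $j\in\Z$ and let $n_1,n_2,\dots$ be positive integers. There exist increasing
sequences $(u_i)_{i\geq0}$ and $(u'_i)_{i\geq0}$ in $\mathcal C$, with
$u_0=u'_0=(1,0)$ and slopes tending to infinity, and integers $j_i\in n_i\Z$ for
$i\geq1$, such that:
\begin{enumerate}[(a)]
\item for $i\geq1$, the first coordinates of $u_i$ and $u'_i$ are at least $2$;
\item the matrices $M_i=\tau_{u_0}^{j}\tau_{u_1}^{j_1}\cdots\tau_{u_i}^{j_i}$
satisfy $M_iu_i=u'_i$ and $M_iu_{i+1}=u'_{i+1}$ for all $i\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Condition (a) says that the slopes are not integers. Start with $u_1=(N,1)$ and
$u'_1=M_0u_1=(N+j,1)$, where $N=|j|+2$. Suppose that $u_i$ and $u'_i=M_{i-1}u_i$
are defined. Whatever $j_i$ is, we will have $M_iu_i=u'_i$.

If $i$ is odd, choose $u_{i+1}$ with a non-integral slope exceeding that of $u_i$
by at least $1$. Put $d=\det(u_i,u_{i+1})>0$ and
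\[
u'_{i+1}=M_{i-1}\tau_{u_i}^{j_i}u_{i+1}=M_{i-1}u_{i+1}+j_id\,u'_i .
\]
This vector is primitive and $\det(u'_i,u'_{i+1})=d$. Its direction tends to that
of $u'_i$ as $j_i\to+\infty$. So for a large multiple $j_i$ of $n_i$ it lies in
$\mathcal C$, and its slope is non-integral and larger than that of $u'_i$.

If $i$ is even, exchange the two sides. Choose $u'_{i+1}$ first, use
$M_i^{-1}=M_{i-1}^{-1}\tau_{u'_i}^{-j_i}$, and let $j_i\to-\infty$. In this way
each sequence of slopes grows by at least $1$ every two steps.
\end{proof}

With these data, define $h(u)=M_iu$ for $u_i\leq u\leq u_{i+1}$. By (b), $h$ is an
increasing bijection from $\mathcal C$ to itself.

\begin{lemma}\label{imagechain}
Let $w_0,\dots,w_r$ be a chain that contains $u_0,\dots,u_s$ and ends with
$w_r=u_s$. Then $h(w_0),\dots,h(w_r)$ is a chain. If $w_1=(a,1)$, then
$h(w_1)=(a+j,1)$. If $0<i<r$ and $w_{i-1}+w_{i+1}=bw_i$, then
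\[
h(w_{i-1})+h(w_{i+1})=b'h(w_i),
\]
where $b'=b+j_m$ if $w_i=u_m$, and $b'=b$ if $w_i$ is none of the $u_m$.
\end{lemma}

\begin{proof}
On any two consecutive vectors of the chain, $h$ is given by the same matrix. On
$w_1$ it is given by $\tau_{u_0}^j$. If $w_i=u_m$, then
$h(w_{i-1})=M_{m-1}w_{i-1}$ and $h(w_{i+1})=M_{m-1}(w_{i+1}+j_mw_i)$. Otherwise a
single matrix gives $h$ on $w_{i-1}$, $w_i$ and $w_{i+1}$.
\end{proof}

\section{Construction of isomorphisms}\label{s4}

This section proves the implication from (4) to (1) in Theorem~A.

\begin{theorem}\label{flexible}
If $|k|=|k'|$ and $\Sk(K)\simeq\Sk(K')$, then $G_K\simeq G_{K'}$.
\end{theorem}

Fix models $X$, $X'$ as in Lemma~\ref{samegraph}, and write $E\mapsto E'$ for the
bijection between the components of their closed fibres. For such a component,
$E^\circ$ denotes the set of its free points on $X$.

\subsection{The correspondence between branches}
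We define recursively pairs $(P,P')$ of \emph{twisted points}. Each pair has a
\emph{height} $\omega(P)\geq0$ and a \emph{twist} $j(P)\in\Z$.

For each component $E$ of $X_0$, choose $P\in E^\circ$ and $P'\in E'^\circ$. This
is a twisted pair of height $0$ and twist $E'^2-E^2$.

Given a twisted pair $(P,P')$, choose parameters at $P$ and $P'$ as in
Subsection~\ref{chains}. Apply Lemma~\ref{PL} with $j=j(P)$ and
$n_i=(\omega(P)+i)!$, and let $h$ be the resulting bijection. We match the
divisor $E_u$ over $P$ with the divisor $E'_{h(u)}$ over $P'$. For each $i\geq1$,
choose $Q\in E_{u_i}^\circ$ and $Q'\in E'^\circ_{u'_i}$. This is a twisted pair of
height $\omega(P)+i$ and twist $-j_i$.

For each $m\geq1$, only finitely many twisted points have height less than $m$.
The construction also ensures that
\begin{equation}\label{small}
\omega(P)\geq m\ \Longrightarrow\ j(P)\equiv0\ \text{ and }\
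M_i\equiv\mathrm{Id}\pmod m\ \text{ for all }i,
\end{equation}
where the $M_i$ are the matrices attached to $P$.

So far we have matched the components of $X_0$ and the divisors $E_u$ over the
twisted points. If $F$ is one of these divisors, then $F^\circ$ contains at most
one twisted point. We call the other points of $F^\circ$ \emph{plain}, and we also
call the nodes of $X_0$ plain. The nodes are matched by the isomorphism of
graphs. The plain points of $F^\circ$ and of $F'^\circ$ form sets of cardinality
$|k|=|k'|$, and we match them by an arbitrary bijection.

Let $(P,P')$ be a pair of plain points. Blow up both and match the two new
divisors. Choose a bijection between their closed points that respects the
intersections with the strict transforms of matched components. Repeat this at
every pair of points so obtained. We get a bijection between the points
infinitely near to $P$ and those infinitely near to $P'$, which preserves
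incidence with the components of the closed fibres. By
Subsection~\ref{branches}, it induces a bijection between the branches through
$P$ and those through $P'$. Corresponding finite sets of branches are resolved by
corresponding blowing-ups.

Now let $c$ be any branch of $K$. It meets $X_0$ at a plain or a twisted point. If
it passes through a twisted point $P$ and $c\neq c_P$, then it passes through a
point $Q$ of one of the sets $E_u^\circ$ over $P$. If $Q$ is again twisted, the
intersection number in \eqref{descent} drops strictly, by Lemma~\ref{PL}(a). So
$c$ passes through only finitely many twisted points. Either $c=c_P$ for a unique
twisted point $P$, or $c$ passes through a unique plain point. The same holds for
$K'$.

Setting $(c_P)'=c_{P'}$, we have thus defined a bijection $c\mapsto c'$ between
all the branches of $K$ and of $K'$. A branch $c$ passes through a twisted point
$P$ if and only if $c'$ passes through $P'$.

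\subsection{Isomorphisms at finite level}
Let $B_n$ be the finite set of branches $c_P$ with $P$ twisted and $\omega(P)<n$.
Call a pair $(n,B)$ \emph{admissible} if $B$ is a finite set of branches
containing $B_n$, and $c_P\in B$ whenever a branch of $B$ passes through the
twisted point $P$. We order pairs by divisibility and inclusion. The admissible
pairs are cofinal.

\begin{proposition}\label{finite}
For every admissible pair $(n,B)$ there is an isomorphism
$f:\pi_B/n\to\pi_{B'}/n$ with the following property:
\begin{itemize}
\item[$(*)$] If $m\mid n$ and $c\in B\setminus B_m$, the induced isomorphism
$\pi_B/m\to\pi_{B'}/m$ maps the closed normal subgroup generated by the inertia
group of $c$ onto the one generated by the inertia group of $c'$.
\end{itemize}
\end{proposition}

\begin{proof}
\textit{Step 1: the models.} Let $P$ be a twisted point with $c_P\in B$. Consider
the finitely many $u$ such that a branch of $B$ meets the set $E_u^\circ$ over
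$P$. Choose $s\geq1$ such that $u_s$ is larger than all of them. Then choose a
chain $w_0,\dots,w_r=u_s$ that contains them and $u_0,\dots,u_s$. Extend this
chain and its image under $h$ to complete chains, in any way.

Go through these points $P$ by increasing height, and realize the two complete
chains at $P$ and at $P'$. This makes sense: if $P$ has positive height, the
divisor on which it lies was included in an earlier chain, because $c_P\in B$
and $(n,B)$ is admissible. At the end, each branch $c_P\in B$ is resolved, and
every other branch of $B$ passes through a plain point of the model. Blow up
corresponding points infinitely near to these until $B$ and $B'$ are resolved.

For each twisted $P$ with $c_P\in B$, the vertices from $E_{w_r}$ up to $c_P$,
the latter excluded, have genus zero and degree two. Apply (P2) to turn $E_{w_r}$
into an arrow, and do the same with $E'_{h(w_r)}$. We obtain graphs $\Delta$ and
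$\Delta'$ whose plumbing groups are those of the two resolutions. The matching of
divisors is an isomorphism $\Delta\to\Delta'$ that preserves arrows and genera.

\textit{Step 2: the self-intersection numbers.} Let $F$ be a weighted vertex of
$\Delta$. We claim that $F'^2\equiv F^2\pmod n$.

The blowing-ups over plain points have the same effect on both sides. So the
claim holds for the divisors they create, and we may ignore these blowing-ups for
the others. Let then $F$ be a component of $X_0$, or a divisor $E_{w_i}$ with
$0<i<r$ over a twisted point. Consider $F'^2-F^2$ before any point of $F^\circ$
is blown up. It equals $j(Q)$ if $F^\circ$ contains a twisted point $Q$, and it
is $0$ if there is none. For the components of $X_0$ this is the definition of
the twist. For $E_{w_i}$ it follows from \eqref{selfint} and
Lemma~\ref{imagechain}.

Suppose that $Q$ exists. If $c_Q\in B$, the chains at $Q$ and $Q'$ lower $F^2$ by
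some $a$ and $F'^2$ by $a+j(Q)$, by Lemma~\ref{imagechain}. The difference then
becomes $0$. If $c_Q\notin B$, then $Q$ is not blown up and $\omega(Q)\geq n$.
The difference stays equal to $j(Q)$, which is divisible by $n$ by \eqref{small}.
This proves the claim.

\textit{Step 3: the inertia groups.} By (P1) and Proposition~\ref{presentation},
we get an isomorphism $f:\pi_B/n\to\pi_{B'}/n$ that matches the generators of
$\pi(\Delta)$ and $\pi(\Delta')$. If $c\in B$ passes through a plain point, it is
an arrow of $\Delta$ and $f(\gamma_c)=\gamma_{c'}$.

Let now $c=c_P$ with $\omega(P)\geq m$, where $m\mid n$. In the notation of
Step~1, $h$ is given on $w_{r-1}$ and $w_r$ by the matrix $M=M_{s-1}$. Write
\[
(0,1)=aw_{r-1}+bw_r=a'Mw_{r-1}+b'Mw_r .
\]
By (P2), $f(\gamma_c)=\alpha^a\beta^b$ and $\gamma_{c'}=\alpha^{a'}\beta^{b'}$,
where $\alpha$ and $\beta$ are the commuting generators attached to
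$E'_{h(w_{r-1})}$ and $E'_{h(w_r)}$. By \eqref{small}, $M$ is congruent to the
identity modulo $m$, so $(a,b)\equiv(a',b')\pmod m$. Hence $f(\gamma_c)$ and
$\gamma_{c'}$ have the same image in $\pi_{B'}/m$. This gives $(*)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{flexible}]
For an admissible pair $(n,B)$, let $\Phi(n,B)$ be the set of isomorphisms
satisfying $(*)$. The groups $\pi_B/n$ and $\pi_{B'}/n$ are topologically
finitely generated, so the isomorphisms between them form a profinite space.
Condition $(*)$ is closed. Thus $\Phi(n,B)$ is compact, and it is non-empty by
Proposition~\ref{finite}.

Let $(m,A)\leq(n,B)$ be admissible pairs. The kernel of $\pi_B/m\to\pi_A/m$ is
the closed normal subgroup generated by the inertia groups of the branches in
$B\setminus A$. None of these branches belongs to $B_m$. So every element of
$\Phi(n,B)$ induces an isomorphism $\pi_A/m\to\pi_{A'}/m$, which again satisfies
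$(*)$. The sets $\Phi(n,B)$ therefore form an inverse system of non-empty compact
spaces, and its limit is non-empty. Since $c\mapsto c'$ is bijective, the pairs
$(n,B')$ are cofinal for $K'$. By \eqref{limit}, an element of the limit is an
isomorphism $G_K\to G_{K'}$.
\end{proof}

\section{Reconstruction of the skeleton}\label{s5}

Fix a prime $\ell$, and write $H^i=H^i(K,\Z/\ell)$. Then
$H^1=K^\times/K^{\times\ell}$. By the Merkurjev--Suslin theorem \cite{MS}, $H^2$
is the quotient of $H^1\otimes H^1$ by the Steinberg relations.

\begin{theorem}\label{recover}
Suppose that there are isomorphisms
$\varphi:H^i(K,\Z/\ell)\to H^i(K',\Z/\ell)$, for $i=1,2$, compatible with the cup
product. Then $|k|=|k'|$ and $\Sk(K)\simeq\Sk(K')$.
\end{theorem}

\subsection{Divisorial valuations}
Two characters $\sigma,\tau\in\Hom(K^\times,\Z/\ell)$ \emph{alternate} if
$\sigma(a)\tau(b)=\sigma(b)\tau(a)$ whenever $a+b=1$. Equivalently, the bilinear
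form $\sigma\wedge\tau$ on $H^1$ factors through the cup product. We then regard
it as a linear form on $H^2$. Let $C(\sigma)$ be the space of characters that
alternate with $\sigma$.

Let $v$ be a valuation of $K$, with ring $O_v$, maximal ideal $\mathfrak m_v$,
residue field $\kappa(v)$ and value group $vK$. Let $D_v$ be the space of
characters vanishing on $1+\mathfrak m_v$, and let $I_v\subseteq D_v$ be the space
of those vanishing on $O_v^\times$. Then
\[
I_v=\Hom(vK,\Z/\ell),\qquad D_v/I_v=\Hom(\kappa(v)^\times,\Z/\ell).
\]
Distinguishing cases according to the signs of $v(a)$ and $v(b)$, one sees that
every element of $I_v$ alternates with every element of $D_v$. We use the
following converse. It is the case of coefficients $\Z/\ell$ of the main theorem
on C-pairs in \cite{To}, and it goes back to \cite{AEJ,BT1}.

\begin{theorem}\label{pairs}
Let $F$ be a field, and let $\sigma,\tau\in\Hom(F^\times/\pm1,\Z/\ell)$ be
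linearly independent characters that alternate. Then $F$ has a valuation $v$ such
that $\sigma,\tau\in D_v$ and $\langle\sigma,\tau\rangle\cap I_v\neq0$.
\end{theorem}

In our fields $-1$ is an $\ell$th power, so every character vanishes on it.

\begin{lemma}\label{centered}
Let $v$ be a valuation of $K$ with $I_v\neq0$ and $\dim D_v\geq2$. Then
$D_v\subseteq D_w$ for some rank one valuation $w$ with $R\subseteq O_w$.
\end{lemma}

\begin{proof}
The ring generated by $O_v$ and $R$ is a valuation ring. If it is not $K$, it has
a center on $X$, and hence finite rank by Abhyankar's inequality. Its rank one
coarsening $w$ satisfies $1+\mathfrak m_w\subseteq1+\mathfrak m_v$, as required.
Suppose that this ring is $K$. Then $v(R)$ is not bounded below in $vK$. We derive
a contradiction.

In the local case, let $a\neq0$ lie in the maximal ideal of $R$. Choose $b\in R$
such that $z=ab^\ell$ has $v(z)<0$. Then $z=(1+z)(1+z^{-1})^{-1}$. Here $1+z$ is
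an $\ell$th power by Hensel's lemma, and $1+z^{-1}\in1+\mathfrak m_v$. So every
element of $D_v$ vanishes on $a$. These elements $a$ generate $K^\times$, whence
$D_v=0$.

In the semi-global case, the restriction $v_0$ of $v$ to $k\ls t$ is non-trivial
and independent of the $t$-adic valuation. A field that is henselian for two
independent valuations is separably closed \cite[Theorem~4.4.1]{EP}. Applying
this to the henselization of $v_0$, we find that $v_0$ has a divisible value
group and an algebraically closed residue field. The group $vK$ is not divisible,
since $I_v\neq0$. By Abhyankar's inequality, it has rational rank one over the
value group of $v_0$, and $\kappa(v)=\kappa(v_0)$. This gives $\dim D_v\leq1$.
\end{proof}

\begin{proposition}\label{divisors}
A non-zero character $\sigma$ satisfies $\dim C(\sigma)\geq3$ if and only if
$\sigma\in I_E$ for some $E\in\D$. In that case $E$ is unique and $C(\sigma)=D_E$.
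\end{proposition}

\begin{proof}
If $w_1\neq w_2$ have rank one, the approximation theorem gives
$K^\times=(1+\mathfrak m_{w_1})(1+\mathfrak m_{w_2})$. So
$D_{w_1}\cap D_{w_2}=0$.

Suppose that $\dim C(\sigma)\geq3$. For each $\tau\in C(\sigma)$ independent of
$\sigma$, Theorem~\ref{pairs} and Lemma~\ref{centered} give a rank one valuation
$w$ with $R\subseteq O_w$ and $\sigma,\tau\in D_w$. By the first paragraph, $w$
depends only on $\sigma$. Hence $C(\sigma)\subseteq D_w$. If $w\notin\D$, then $w$
is either a branch or has residue field $k$ and rational rank at most two. In
both cases $\dim D_w\leq2$. Therefore $w=E\in\D$.

For $\tau\in C(\sigma)$, the characters of $\kappa(E)^\times$ induced by $\sigma$
and $\tau$ alternate. They are linearly dependent, because
$H^2(\kappa(E),\Z/\ell)=0$ by Tsen's theorem. If $\sigma\notin I_E$, this gives
$C(\sigma)\subseteq\langle\sigma\rangle+I_E$, which has dimension two. So
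$\sigma\in I_E$.

Conversely, if $\sigma\in I_E$, then $C(\sigma)$ contains the infinite-dimensional
space $D_E$. By the above it equals $D_E$.
\end{proof}

The transpose of $\varphi$ preserves alternation. By Proposition~\ref{divisors},
it induces a bijection $E\mapsto E'$ from $\D$ to $\D'$, under which $I_E$ and
$D_E$ correspond to $I_{E'}$ and $D_{E'}$. The quotient of $H^1$ by the orthogonal
of $D_E$ is an extension of $\Z/\ell$ by
$\kappa(E)^\times/\kappa(E)^{\times\ell}$. It has cardinality $|k|$, so
\begin{equation}\label{card}
|k|=|k'|.
\end{equation}

For a prime divisor $C$, let
$\partial_C:H^2\to\kappa(C)^\times/\kappa(C)^{\times\ell}$ be the residue map,
given on symbols by the tame symbol. For $E\in\D$, let $v_E\in I_E$ be the
valuation modulo $\ell$. If $\tau\in D_E$ and $\beta\in H^2$, then
$(v_E\wedge\tau)(\beta)$ is, up to sign, the value on $\partial_E\beta$ of the
character induced by $\tau$. Consequently
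\begin{equation}\label{support}
\partial_E\beta=0\iff\partial_{E'}\varphi(\beta)=0 .
\end{equation}

\subsection{Supports of Brauer classes}
For every model $X$, residues and orders of vanishing give a complex \cite{Ka}
\begin{equation}\label{kato}
H^2\longrightarrow\bigoplus_C\kappa(C)^\times/\kappa(C)^{\times\ell}
\longrightarrow\bigoplus_P\Z/\ell ,
\end{equation}
where $C$ runs over the prime divisors and $P$ over the closed points of $X$. It
is exact in the middle (compare \cite{COP}). Indeed, by purity it is a row of the
coniveau spectral sequence, and its middle homology is the term $E_2^{1,2}$.
Since $\dim X=2$, this term equals $E_\infty^{1,2}$. It is thus a subquotient of
$H^3(X,\Z/\ell)=H^3(X_0,\Z/\ell)=0$.

When $X$ is blown up and $B$ is enlarged, $\Gamma(X,B)$ changes by subdividing
edges and attaching trees. The new vertices are rational curves or branches. We
identify each edge with the segment of monomial valuations at the corresponding
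node, taken up to scaling. The spaces $|\Gamma(X,B)|$ then form a directed family
under inclusion, and $\D$ is dense in each edge.

By a \emph{subgraph} we mean a subcomplex of some $|\Gamma(X,B)|$ in which no
branch is an isolated point. Subgraphs are stable under finite unions and
intersections. A subgraph $Z$ is the closure of $Z\cap\D$.

Let $\beta\in H^2$. Choose $B$ containing the branches at which $\beta$ has a
non-zero residue, and a model $X$ resolving $B$. Let $C$ be a component of
$X_0\cup B$. By \eqref{kato}, $\partial_C\beta$ has order zero modulo $\ell$ at
the smooth points of $X_0\cup B$. At a node, the orders of the two residues are
opposite. Let $Z(\beta)\subseteq|\Gamma(X,B)|$ consist of the vertices with a
non-zero residue and of the closed edges at whose node these orders are non-zero.
This is a subgraph, because a residue on a branch is determined by its order.

If we blow up a smooth point of $X_0\cup B$, the residue on the new projective
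line has order zero everywhere, so it vanishes. If we blow up a node with orders
$\pm a$, the new residue has orders $\mp a$ at two points and zero elsewhere. It
vanishes exactly when $a=0$. Hence $Z(\beta)$ does not depend on $(X,B)$, and
\begin{equation}\label{trace}
Z(\beta)\cap\D=\{E\in\D:\partial_E\beta\neq0\}.
\end{equation}

\begin{lemma}\label{twoclasses}
Every subgraph is of the form $Z(\beta_1)\cap Z(\beta_2)$.
\end{lemma}

\begin{proof}
Let $Z$ be a subcomplex of $|\Gamma(X,B)|$ with no isolated branch. At the node
corresponding to each edge of $Z$, prescribe the orders $1$ and $-1$ on the two
components. For each vertex $E\in\D$ of $Z$, choose a non-empty finite set of
smooth points of $X_0\cup B$ on $E$, and prescribe the order $1$ at each of them.
Choose the number of points so that the total of the orders on $E$ is divisible
by $\ell$. Through each new point draw a branch transversal to $E$, and prescribe
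the order $-1$ on it.

Since $\Pic^0(E)$ is divisible, the orders on $E$ are those of a rational function
modulo $\ell$. By the exactness of \eqref{kato}, there is a class $\beta_1$ whose
residues have the prescribed orders and whose other residues on $X$ vanish. Then
$Z(\beta_1)$ is the union of $Z$ and of the edges leading to the new branches. A
second choice of points, disjoint from the first, gives $\beta_2$.
\end{proof}

\begin{lemma}\label{genus}
Let $E\in\D$ have genus $g$. The group of classes $\beta$ with
$Z(\beta)\subseteq\{E\}$, modulo those with $Z(\beta)=\emptyset$, has order
$\ell^{2g}$.
\end{lemma}

\begin{proof}
Take a model on which $E$ appears. The map $\partial_E$ embeds this quotient in the
kernel of $\kappa(E)^\times/\kappa(E)^{\times\ell}\to\bigoplus_{P\in E}\Z/\ell$.
The embedding is onto by the exactness of \eqref{kato}, and the kernel is
isomorphic to $\Pic(E)[\ell]$.
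\end{proof}

\begin{proof}[Proof of Theorem~\ref{recover}]
We already know \eqref{card}. By \eqref{support}, \eqref{trace} and
Lemma~\ref{genus}, the bijection $E\mapsto E'$ preserves the genus.

For a subgraph $Z=Z(\beta_1)\cap Z(\beta_2)$, put
$Z'=Z(\varphi\beta_1)\cap Z(\varphi\beta_2)$. By \eqref{support} and
\eqref{trace}, $Z'\cap\D'$ is the image of $Z\cap\D$. A subgraph is the closure of
its divisorial points. Hence, by Lemma~\ref{twoclasses} applied to both fields,
$Z\mapsto Z'$ is an isomorphism between the two lattices of subgraphs.

Fix $Z$. The subgraphs contained in $Z$ form a basis for the closed sets of this
compact space. A point outside one of them lies in another one disjoint from it.
As in \cite{Wal}, sending a point to the set of subgraphs containing it therefore
identifies $Z$ with the space of maximal filters of this lattice. The same holds
for $Z'$. We obtain a homeomorphism $Z\to Z'$ that sends each subgraph to its
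image. In particular it extends $E\mapsto E'$, so it preserves the genus.

Let $X'$ be a model of $K'$. Take $Z=|\Gamma(X,B)|$ large enough for $Z'$ to
contain $|\Gamma_{X'}|$. Being homeomorphic to $Z$, the subgraph $Z'$ is
connected. So it is obtained from $|\Gamma_{X'}|$ by attaching trees without
points of positive genus, just as $Z$ is obtained from $|\Gamma_X|$. The
topological description given after Definition~\ref{defsk} now shows that
$\Sk(K)\simeq\Sk(K')$.
\end{proof}

\subsection{The classification}

\begin{proof}[Proof of Theorem~A]
Condition (4) implies (1) by Theorem~\ref{flexible}. Clearly (1) implies (2) for
every $\ell$, and (2) implies (4) by Theorem~\ref{recover}.

It remains to include (3). By Harrison's criterion (see \cite{PSCL}), two fields
of characteristic different from $2$ have isomorphic Witt rings if and only if
there is an isomorphism between their groups of square classes that preserves the
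class of $-1$ and the vanishing of quaternion symbols. Here $-1$ is a square. By
\cite{MS}, the criterion is then equivalent to the hypothesis of
Theorem~\ref{recover} for $\ell=2$. So (1) implies (3), and (3) implies (4).
\end{proof}

\begin{proof}[Proof of Corollary~B]
The blowing-up of the closed point of $\operatorname{Spec}k[[x,y]]$ and the
projective line over $k[[t]]$ both have a single rational curve as closed fibre.
So both skeleta are a point of genus zero. The link of a complex normal surface
singularity has first Betti number $b_1(\Gamma_X)+2\sum_Eg(E)$, where $E$ runs
over the components of $X_0$. This number vanishes exactly when the skeleton is a
point of genus zero.
\end{proof}

\begin{example}
The function fields of elliptic curves over $k\ls t$ have exactly three absolute
Galois groups. If the reduction is good, the skeleton is a point of genus one, and
the group is that of any simple elliptic singularity over $k$. If the reduction is
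multiplicative, the skeleton is a circle, and the group is that of any cusp
singularity. If the reduction is additive, the skeleton is a point of genus zero,
and the group is that of $k\ls{x,y}$.
\end{example}

\begin{remark}\label{inertia}
In the local case, $R^\times$ is the maximal divisible subgroup of $K^\times$ and
generates the ring $R$. So non-isomorphic singularities have non-isomorphic
fraction fields, and Theorem~A provides many distinct fields with the same Galois
group. For instance, the fields of the singularity $z^2=xy$ and of a smooth point
have isomorphic Galois groups. The quotients of these groups by the inertia groups
of all branches are $\Z/2$ and the trivial group. Hence no isomorphism between
them respects the inertia groups of the branches. In Section~\ref{s4} this
compatibility is required only in the weak form $(*)$: modulo each $m$, it holds
for all but finitely many branches.
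\end{remark}

\end{document}
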